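\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Sch}{{\mathcal{S}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\lsm}{\lesssim}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}

\title[Flexibility and non-squeezing for supercritical NLS]{Flexibility and symplectic non-squeezing\\ for supercritical NLS on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the defocusing nonlinear Schr\"odinger equation on the line with any odd power $p\geq 23$, we show that smooth solutions join arbitrarily small $L^2$ neighborhoods of any two functions of equal mass, in any prescribed time. A sharp form of symplectic non-squeezing follows, although the equation is supercritical in its symplectic phase space.
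\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation
\begin{align}\label{nls}\tag{NLS}
iu_t+u_{xx}=|u|^{2k}u,\qquad (t,x)\in\R\times\R,
\end{align}
where $k$ is a positive integer. We write $p=2k+1$ for the power. Initial data in the Schwartz class $\Sch$ lead to unique global solutions, which remain in $\Sch$ and conserve the mass $\|u\|_2^2$. Throughout, \emph{solution} means such a Schwartz solution, and $\Phi_t:\Sch\to\Sch$ denotes the flow.

The symplectic Hilbert space of \eqref{nls} is $L^2(\R)$, and the equation is supercritical there when $k>2$. We determine, for large $k$, the closure of the flow in this space.

\begin{thm}[Flexibility]\label{T:flex}
Let $k\geq 11$. Given times $t_1<\dots<t_n$, functions $f_1,\dots,f_n\in L^2(\R)$ of equal norm, and $\eps>0$, there is a solution $u$ to \eqref{nls} with
$$
\|u(t_j)-f_j\|_2<\eps\qtq{for}1\leq j\leq n.
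$$
\end{thm}

No forcing or control is applied: $u$ is an exact smooth solution of the autonomous equation. The theorem says that conservation of mass is the only law of motion that survives strong $L^2$ limits taken at each time. In particular, it identifies the image of a ball.

\begin{thm}[Non-squeezing for supercritical NLS]\label{T:nsqz}
Let $k\geq11$, $z_*\in L^2(\R)$, $R>0$, and $T>0$. The $L^2$ closure of $\Phi_T(B(z_*,R)\cap\Sch)$ is
\begin{equation}\label{shell}
\bigl\{g\in L^2(\R):\ \bigl|\|g\|_2-\|z_*\|_2\bigr|\leq R\bigr\}.
\end{equation}
Consequently, if $\|l\|_2=1$, $\alpha\in\C$, and $r>0$, then a solution with $u(0)\in B(z_*,R)$ and
$$
|\langle l,u(T)\rangle-\alpha|>r
$$
exists if and only if $r<R+\|z_*\|_2+|\alpha|$. In particular, one exists whenever $r<R$.
\end{thm}

The last assertion is the analogue of Gromov's theorem \cite{Gromov}. Its study for PDE was begun by Kuksin \cite{Kuksin} and Bourgain \cite{Bourgain}; see also \cite{AM,CKSTT,Mendelson}. It is not automatic, since Abbondandolo \cite{Abb} has shown that general symplectomorphisms of Hilbert space can squeeze. Our starting point is the paper \cite{KVZ1} of Killip, Visan, and Zhang. They prove non-squeezing for \eqref{nls} with $k=1$, by a method that covers all mass-subcritical powers. In \cite{KVZ2} they reach the critical case, treating the cubic equation on $\R^2$. All of these PDE results concern equations that are at least locally well-posed in their symplectic phase space. We know of no earlier non-squeezing theorem for a mass-supercritical NLS.

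The arguments of \cite{KVZ1,KVZ2} rest on continuity of the flow in the weak topology of $L^2$. By Theorem~\ref{T:flex}, nothing of the kind is available here. If $t\neq0$ and $f\in L^2\setminus\{0\}$, then $\Phi_t(f')$ has no limit, even as a distribution, when $f'\in\Sch$ tends \emph{strongly} to $f$. Another immediate consequence is that any continuous functional on $L^2$ that is conserved, or merely monotone, along solutions is a function of the mass. Gromov's theorem plays no part in our proof.

Supercritical equations are known to be unstable in other ways. Christ, Colliander, and Tao \cite{CCT} proved that the flow is not uniformly continuous on bounded subsets of $L^2$. In supercritical spaces $H^s$ with $s>0$ there is norm inflation and loss of regularity \cite{AC,CCT,Thomann}. In those constructions, a concentrated wave acts on itself. Here, waves of vanishing mass must change a separate wave of fixed size by a definite amount. A related effect appears in Molinet's work \cite{Molinet} on the circle, where high frequencies of non-vanishing mass rotate the low frequencies by a constant phase.

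We now describe the proof. A wave packet of height $A$, width $1/N$, and speed $1/\tau$ shifts the phase of a slow wave through which it passes by about $\tau A^{2k}/N$. We choose the parameters so that this equals one, while the mass $A^2/N$ of the packet tends to zero. A single packet produces a constant shift. If a second packet overtakes the first, there is an additional shift at the place where they overlap. In the limit, the slow wave is instantaneously multiplied by a non-constant unimodular function. We call this a \emph{kick}. Two kicks, separated by a short free flight, suffice to move any state close to any other of the same mass. This last step is borrowed from bilinear control theory; see Beauchard and Pozzoli \cite{BP}.

The difficulty is that the packets are strongly nonlinear. While they cross the slow wave, their own phase turns through an angle of order $N$, so Gronwall's inequality loses a factor $e^{CN}$. In Section~\ref{S:3} we overcome this with a three-phase approximate solution whose error is exponentially small. The use of exponential accuracy for this purpose goes back to G\'erard \cite{Gerard} and Thomann \cite{Thomann} in the case of a single phase. Our iteration is in the spirit of Neishtadt \cite{Neishtadt}. For multiphase expansions in the weakly nonlinear regime, see \cite{CDS}.

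Afterwards the packets explode under their own pressure, and we have no description of them at all. We must nevertheless show that the debris does not come back and disturb the slow wave. This is done in Section~\ref{S:4}. We use a modulated energy, in the sense of Brenier \cite{Brenier}, built on a rarefaction wave, together with a localized form of the interaction Morawetz inequality of \cite{CGT,PV}. Sections~\ref{S:5} and~\ref{S:6} assemble the kicks.

We do not expect the condition $k\geq 11$ to be optimal. It comes from the losses in Section~\ref{S:3}. The powers $3\leq k\leq 10$, the focusing equation, and higher dimensions are not treated here.

\section{Preliminaries}

We write $F(u):=|u|^{2k}u$ and assume from now on that $k\geq11$. Implicit constants may always depend on $k$.

We use the following classical facts; see \cite{Cazenave,GV,HNT}. Solutions are smooth functions of time with values in $\Sch$, with bounds that are uniform for $t$ in a compact interval and data in a bounded subset of $\Sch$. The flow is jointly continuous in time and in the data for the $H^1$ topology. Solutions conserve the mass and the energy
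$$
E(u):=\int_\R |u_x|^2+\tfrac1{k+1}|u|^{2k+2}\,dx.
$$
As $k\geq2$, the pseudoconformal energy
$$
\mathcal P(t):=\int_\R |(x+2it\partial_x)u(t)|^2+\tfrac{4t^2}{k+1}|u(t)|^{2k+2}\,dx
$$
is non-increasing for $t\geq0$. Applying $\|f\|_\infty^2\leq\|f\|_2\|f'\|_2$ to $u$ and to $e^{-ix^2/4t}u$ gives
\begin{equation}\label{Linfty}
\|u(t)\|_\infty^2\leq\|u\|_2E(u)^{1/2}\qtq{and}\|u(t)\|_\infty^2\leq t^{-1}\|u\|_2\mathcal P(t)^{1/2}\quad(t>0).
\end{equation}
By Gronwall's inequality, any two solutions obey
\begin{equation}\label{Lip}
\|u(t)-v(t)\|_2\leq\|u(t_0)-v(t_0)\|_2\exp\Bigl(C\Bigl|\int_{t_0}^t\|u\|_\infty^{2k}+\|v\|_\infty^{2k}\,dt'\Bigr|\Bigr).
\end{equation}

We also need the local conservation laws with a source. Let $\rho[z]:=|z|^2$ and $\mu[z]:=2\Im(\bar zz_x)$. If $iz_t+z_{xx}=H$, then
\begin{equation}\label{local}
\begin{aligned}
\rho_t+\mu_x&=2\Im(\bar zH),\\
\mu_t+\partial_x\bigl(4|z_x|^2-\rho_{xx}\bigr)&=2\Re(\bar Hz_x-\bar zH_x).
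\end{aligned}
\end{equation}

Finally, we record a stability estimate on the time scale $t=\tau s$. For $0<\tau\leq1$, let $\|f\|_{(\tau)}:=\|f\|_2+\tau\|f'\|_2$. Note that $\|f\|_\infty^2\leq\tau^{-1}\|f\|_{(\tau)}^2$.

\begin{lem}[Stability]\label{L:stab}
There is $C_0=C_0(k)$ with the following property. Suppose that $B\geq1$ and that $\tilde u\in C^1([0,s_0];\Sch)$ satisfies
$$
i\tilde u_s+\tau\tilde u_{xx}=\tau F(\tilde u)+e\qtq{and}|\tilde u|+\tau|\tilde u_x|\leq B.
$$
Suppose also that
$$
\eta:=\exp(C_0s_0\tau B^{2k})\int_0^{s_0}\|e(s)\|_{(\tau)}\,ds<\tau^{1/2}.
$$
Then $\|\Phi_{\tau s}(\tilde u(0))-\tilde u(s)\|_{(\tau)}\leq\eta$ for $0\leq s\leq s_0$.
\end{lem}

\begin{proof}
Let $\delta(s)$ denote the difference. As long as $\|\delta\|_{(\tau)}\leq\tau^{1/2}$, we have $\|\delta\|_\infty\leq 1$, and hence $\|F(\tilde u+\delta)-F(\tilde u)\|_{(\tau)}\leq C_0B^{2k}\|\delta\|_{(\tau)}$. The linear flow preserves $\|\cdot\|_{(\tau)}$. The claim follows from Gronwall's inequality and a continuity argument.
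\end{proof}

\section{Passage of two wave packets}\label{S:3}

Let $\mathcal G$ denote the set of $f\in C_c^\infty(\R)$ such that $\|f^{(m)}\|_\infty\leq C^{m+1}(m!)^2$ for some $C$ and all $m\geq0$. This Gevrey class contains bump functions and is dense in $\Sch$. Fix a non-zero $\beta\in\mathcal G$ supported in $[-1,1]$ with $0\leq\beta\leq1$, and define
\begin{equation}\label{Theta}
\Theta(x):=(k+1)\sum_{i=0}^k\binom ki^2\int_\R\beta(y)^{2i}\beta(y-x)^{2k-2i}\,dy=c_*+\kappa(x).
\end{equation}
Here the constant $c_*>0$ collects the terms $i=0$ and $i=k$. The function $\kappa\in C_c^\infty$ is non-negative and is not identically zero.

For a large integer $N$, set
\begin{equation}\label{param}
\tau:=N^{2-k},\qquad A:=N^{\frac12-\frac1{2k}},\qquad v_0:=0,\quad v_1:=1,\quad v_2:=1+\tfrac1N.
\end{equation}
The relations that we will use are
\begin{equation}\label{param2}
\tau A^{2k}=N,\qquad A^2/N\to0,\qquad \tau N^9\leq1.
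\end{equation}
Given $f\in\mathcal G$ and $\lambda>0$, choose $S\geq4$ so that $f$ is supported in $[-S+3,S-3]$. Let $u_N$ be the solution with data
\begin{equation}\label{data}
u_N(0,x)=f(x)+\lambda^{\frac1{2k}}A\sum_{j=1}^2\beta\bigl(N(x+v_jS)\bigr)e^{iv_jx/2\tau}.
\end{equation}
Implicit constants may depend on $f$, $\beta$, $\lambda$, and $S$, but never on $N$.

\begin{defn}\label{D:out}
A sequence of Schwartz functions, indexed by $N$, is \emph{outgoing with cores} $g_N$ if it has the form
$$
g_N+a_{1,N}\,e^{iv_1x/2\tau}+a_{2,N}\,e^{iv_2x/2\tau}+r_N,
$$
where
\begin{enumerate}
\item the $g_N$ are supported in $[-S+3,S-3]$ and bounded in $\Sch$;
\item $a_{j,N}$ is supported in $\{|x-v_jS|\leq\frac1N\}$, with $|a_{j,N}|\lsm A$ and $|a_{j,N}'|\lsm N^2A$;
\item $\|r_N\|_{(\tau)}^2\lsm N\tau$.
\end{enumerate}
\end{defn}

\begin{prop}[Passage]\label{P:pass}
The sequence $u_N(2S\tau)$ is outgoing, with cores that converge to $e^{-i\lambda\Theta}f$ in $\Sch$.
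\end{prop}

The rest of this section is devoted to the proof. We work in the variables $(s,x)\in[0,2S]\times\R$, where $t=\tau s$.

\subsection{The profile equations}

For $j=1,2$, let $\phi_j:=(2v_jx-v_j^2s)/4\tau$. We look for an approximate solution of the form $\tilde u=\mathbf u(s,x,\phi_1,\phi_2)$, where
$$
\mathbf u(s,x,\omega)=\sum_{n\in\Z^2}\mathbf u_n(s,x)e^{in\cdot\omega},\qquad\omega\in\T^2,
$$
is a trigonometric polynomial in $\omega$. Direct computation gives
$$
i\tilde u_s+\tau\tilde u_{xx}-\tau F(\tilde u)=\sum_nR_ne^{in\cdot\phi},
$$
where
\begin{equation}\label{Rn}
R_n=i\bigl(\partial_s+v(n)\partial_x\bigr)\mathbf u_n+\tau\partial_x^2\mathbf u_n-\frac{\Omega(n)}{4\tau}\mathbf u_n-\tau F(\mathbf u)_n,
\end{equation}
with $v(n):=n_1v_1+n_2v_2$ and $\Omega(n):=v(n)^2-n_1v_1^2-n_2v_2^2$.

The three \emph{principal} harmonics are $n^0=(0,0)$, $n^1=(1,0)$, and $n^2=(0,1)$. They satisfy $v(n^j)=v_j$ and $\Omega(n^j)=0$. Let $\Gamma$ be the set of all other $n$ with $|n|:=|n_1|+|n_2|\leq N/4$. Then
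\begin{equation}\label{nonres}
|\Omega(n)|\geq N^{-2}\qtq{for all}n\in\Gamma.
\end{equation}
Indeed, with $m=n_1+n_2$ we have
$$
N^2\Omega(n)=(m-1)N(mN+2n_2)+n_2(n_2-1).
$$
This integer is positive if $m\notin\{0,1\}$. It equals $n_2(n_2-1-2N)\neq0$ if $m=0$, and it equals $n_2(n_2-1)\neq0$ if $m=1$.

If $\mathbf a=\sum_{j=0}^2a_je^{in^j\cdot\omega}$ contains only principal harmonics, then expanding $F$ shows that
$$
F(\mathbf a)_{n^j}=a_jP_j(|a_0|^2,|a_1|^2,|a_2|^2),
$$
where $P_j$ is a homogeneous polynomial of degree $k$ with real coefficients. Collecting the terms that are linear in $a_0$, we find
\begin{equation}\label{P0}
P_0(0,Y_1,Y_2)=(k+1)\sum_{i=0}^k\binom ki^2Y_1^iY_2^{k-i}.
\end{equation}

Since the $P_j$ are real, their large contribution can be absorbed into phases. Let
$$
I_jg(s,x):=\int_0^sg\bigl(s',x-v_j(s-s')\bigr)\,ds',
$$
which inverts $\partial_s+v_j\partial_x$. Our unknown is $X=(b_0,b_1,b_2,\mathbf h)$, where the $b_j$ are functions of $(s,x)$ and $\mathbf h$ has harmonics only in $\Gamma$. It determines
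\begin{equation}\label{ansatz}
\psi_j:=\tau I_jP_j(|b_0|^2,|b_1|^2,|b_2|^2),\qquad a_j:=b_je^{-i\psi_j},\qquad\mathbf u:=\mathbf a+\mathbf h.
\end{equation}
Our first guess is $X^0=(b_0^0,b_1^0,b_2^0,0)$, where
$$
b_0^0:=f(x)\qtq{and}b_j^0:=\lambda^{\frac1{2k}}A\,\beta\bigl(N(x-v_j(s-S))\bigr)\qtq{for}j=1,2.
$$
We write $\psi_j^0$ and $a_j^0$ for the corresponding phases and amplitudes. To improve this guess, we iterate the map $\mathcal TX=(b_0^+,b_1^+,b_2^+,\mathbf h^+)$ defined by
\begin{equation}\label{Tmap}
\begin{aligned}
b_j^+&:=b_j^0-iI_j(e^{i\psi_j}G_j),\qquad G_j:=\tau\bigl[F(\mathbf a+\mathbf h)-F(\mathbf a)\bigr]_{n^j}-\tau\partial_x^2a_j,\\
\mathbf h_n^+&:=\frac{4\tau}{\Omega(n)}\Bigl[i\bigl(\partial_s+v(n)\partial_x\bigr)\mathbf h_n+\tau\partial_x^2\mathbf h_n-\tau F(\mathbf u)_n\Bigr],\qquad n\in\Gamma.
\end{aligned}
\end{equation}
With these definitions, \eqref{Rn} becomes
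\begin{equation}\label{resid}
R_n=\begin{cases}
ie^{-i\psi_j}(\partial_s+v_j\partial_x)(b_j-b_j^+),&n=n^j,\\[1pt]
\frac{\Omega(n)}{4\tau}(\mathbf h_n^+-\mathbf h_n),&n\in\Gamma,\\[1pt]
-\tau F(\mathbf u)_n,&|n|>N/4.
\end{cases}
\end{equation}

The iteration preserves supports. Define
$$
\Sigma_0:=\{|x|\leq S-3\}\qtq{and}\Sigma_j:=\{|x-v_j(s-S)|\leq\tfrac1N\}\qtq{for}j=1,2.
$$
Given $n\in\Z^2$, put $n_0:=1-n_1-n_2$. We claim that every iterate of $X^0$ has the following property, for $j=0,1,2$:
\begin{equation}\label{supp}
\mathbf u_n\text{ is supported in }\Sigma_j\text{ whenever }n_j\neq0.
\end{equation}
Indeed, in each monomial of $F(\mathbf u)_n$, the index $n_j$ is the alternating sum of the corresponding indices of the $2k+1$ factors. If $n_j\neq0$, then some factor is therefore supported in $\Sigma_j$. Moreover, $I_j$ preserves the class of functions supported in $\Sigma_j$. This proves the claim.

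A harmonic that is not principal has at least two non-zero indices, and the sets $\Sigma_j$ are disjoint at $s=0$ and at $s=2S$. Hence $\mathbf h$ vanishes at these two times.

\subsection{Estimates for the iteration}

Each application of $\mathcal T$ costs two derivatives, and we will apply it about $N$ times. Let $J:=2N+4$ and $\sigma:=cN^{-2}$, where $c>0$ is a small constant. For $0\leq q\leq J$, define
$$
M_m(g):=\max_{|\gamma|=m}\sup_{s,x}|\partial_{s,x}^\gamma g|,\qquad
|g|_q:=\sum_{m=0}^q\frac{\sigma^m}{m!}M_m(g),\qquad
\|\mathbf u\|_{[q]}:=\sum_nK^{|n|}|\mathbf u_n|_q.
$$
The constant $K\geq2$ is independent of $N$ and will be specified in \eqref{K}. Implicit constants may depend on it. We write $|g|_q'$ for the sum defining $|g|_q$ with the term $m=0$ omitted.

\begin{lem}\label{L:alg}
The norms $|\cdot|_q$ and $\|\cdot\|_{[q]}$ are submultiplicative. Moreover, uniformly for $1\leq q\leq J$,
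\begin{gather}
|gh|_q'\leq|g|_q'|h|_q+|g|_q|h|_q',\qquad|\partial_{s,x}g|_{q-1}\lsm N^3|g|_q,\label{alg1}\\
|I_jg|_q\lsm|g|_q,\qquad|I_jg|_q'\lsm|g|_q'+\sigma|g|_q,\label{alg2}\\
|e^{i\psi}|_q\leq\exp\bigl(|\psi|_q'\bigr)\quad\text{for real }\psi.\label{alg3}
\end{gather}
\end{lem}

\begin{proof}
The product estimates follow from the Leibniz rule, and differentiation costs at most $q/\sigma\lsm N^3$. The operator $I_j$ commutes with $\partial_x$ and satisfies $\partial_sI_jg=g-v_jI_j\partial_xg$. Hence
$$
M_m(I_jg)\leq v_2^m\bigl(2SM_m(g)+mM_{m-1}(g)\bigr).
$$
This gives \eqref{alg2}, because $v_2^J\lsm1$. By the Fa\`a di Bruno formula, $M_m(e^{i\psi})/m!$ is at most the coefficient of $\zeta^m$ in $\exp(\sum_{i=1}^qM_i(\psi)\zeta^i/i!)$ for $m\leq q$. This gives \eqref{alg3}.
\end{proof}

Now set $\tn X_q:=\sum_j|b_j|_q+N^2\|\mathbf h\|_{[q]}$.

\begin{lem}\label{L:contr}
Let $c$ be sufficiently small and $N$ sufficiently large. Then $X^1:=\mathcal TX^0$ satisfies
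\begin{equation}\label{first}
|b_j^1-b_j^0|_{J-2}\lsm\tau N^4A\qtq{and}\tn{X^1-X^0}_{J-2}\lsm\tau N^5A.
\end{equation}
If $2\leq q\leq J$ and $X,\tilde X$ lie within distance $1/N$ of $X^0$ in the norm $\tn\cdot_q$, then
\begin{equation}\label{contr}
\tn{\mathcal TX-\mathcal T\tilde X}_{q-2}\lsm N^{-1}\tn{X-\tilde X}_q,
\end{equation}
uniformly in $q$.
\end{lem}

\begin{proof}
As $f,\beta\in\mathcal G$, we have $\sigma^mM_m(b_j^0)/m!\lsm A(Cc/N)^mm!$. Since $m!\leq J^{m-1}$ for $1\leq m\leq J$, a small choice of $c$ gives
$$
|b_j^0|_J\lsm A\qtq{and}|b_j^0|_J'\lsm A/N.
$$
By \eqref{param2} and \eqref{alg1}, the integrand $\tau P_j$ in the definition of $\psi_j^0$ satisfies $|\tau P_j|_J\lsm N$ and $|\tau P_j|_J'\lsm1$. Thus $|\psi_j^0|_J'\lsm1$ by \eqref{alg2}, and so
$$
|e^{\pm i\psi_j^0}|_J\lsm1\qtq{and}|a_j^0|_J\lsm A.
$$
After halving $c$, these bounds also hold with $2\sigma$ in place of $\sigma$. This implies $|\partial_x^2a_j^0|_{J-2}\lsm\sigma^{-2}A\lsm N^4A$, which proves the first estimate in \eqref{first}. By \eqref{nonres}, we have $\|\mathbf h^1\|_{[J]}\lsm\tau N^2\cdot\tau A^{2k+1}=\tau N^3A$. This proves the second.

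For \eqref{contr}, write $\delta:=\tn{X-\tilde X}_q$. Since $\tau A^{2k-1}=N/A$, we have $|\psi_j-\psi_j^0|_q\lsm1/A$ and $|\psi_j-\tilde\psi_j|_q\lsm N\delta/A$. Submultiplicativity then gives $|e^{\pm i\psi_j}|_q\lsm1$ and $|a_j|_q\lsm A$, as well as
\begin{equation}\label{lipphase}
|e^{\pm i\psi_j}-e^{\pm i\tilde\psi_j}|_q\lsm\frac NA\sum_i|b_i-\tilde b_i|_q\qtq{and}|a_j-\tilde a_j|_q\lsm N\delta.
\end{equation}
We also know that $\|\mathbf h\|_{[q]},\|\tilde{\mathbf h}\|_{[q]}\leq N^{-3}$ and $\|\mathbf h-\tilde{\mathbf h}\|_{[q]}\leq N^{-2}\delta$. Every monomial of $F(\mathbf a+\mathbf h)-F(\mathbf a)$ contains a factor $\mathbf h$ or $\bar{\mathbf h}$. Therefore
\begin{align*}
|G_j|_{q-2}&\lsm N\cdot N^{-3}+\tau N^6A,\\
|G_j-\tilde G_j|_{q-2}&\lsm N\cdot N^{-2}\delta+\tfrac NA\cdot N^{-3}\cdot N\delta+\tau N^6\cdot N\delta.
\end{align*}
Combining these with \eqref{alg2} and \eqref{lipphase}, we obtain
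$$
|b_j^+-\tilde b_j^+|_{q-2}\lsm(N^{-1}+\tau N^7)\delta.
$$
Finally, \eqref{nonres} and the bound $|v(n)|\leq N$ on $\Gamma$ give
$$
N^2\|\mathbf h^+-\tilde{\mathbf h}^+\|_{[q-2]}\lsm\tau N^4\bigl[(N^4+\tau N^6)N^{-2}\delta+N\cdot N\delta\bigr]\lsm\tau N^6\delta.
$$
In view of \eqref{param2}, this proves \eqref{contr}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:pass}}

Let $X^m:=\mathcal T^mX^0$. Note that $\tau N^5A\leq N^{-3}$. By Lemma~\ref{L:contr} and induction, $\tn{X^m-X^0}_{J-2m}\leq1/N$ and
$$
\tn{X^{m+1}-X^m}_{J-2m-2}\lsm(C/N)^m\tau N^5A\qtq{for}0\leq m\leq N.
$$
We take $X:=X^N$ and let $\tilde u$ be the corresponding function. Using \eqref{first} for the first step and summing over the others, we get
\begin{equation}\label{final}
|b_j-b_j^0|_2\lsm\tau N^4A,\qquad\|\mathbf h\|_{[2]}\lsm\tau N^3A,\qquad\tn{\mathcal TX-X}_2\lsm(C/N)^N.
\end{equation}

For large $N$, it follows that $|\tilde u|+\tau|\tilde u_x|\leq B:=4\lambda^{1/2k}A$. The exponential factor in Lemma~\ref{L:stab} is then $e^{C_1N}$, where $C_1:=2SC_04^{2k}\lambda$ does not depend on $K$. We choose
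\begin{equation}\label{K}
K:=e^{4(C_1+1)}.
\end{equation}
By \eqref{supp}, the error $e=\sum R_ne^{in\cdot\phi}$ is supported in a bounded interval. We estimate the first two cases of \eqref{resid} by \eqref{final}, and the third by $\|\tau F(\mathbf u)\|_{[2]}\lsm NA$. This yields
$$
\|e(s)\|_{(\tau)}\lsm N^{C}\bigl[(C/N)^N+K^{-N/4}\bigr]\lsm N^Ce^{-(C_1+1)N}.
$$
Since $\mathbf h$ and the $\psi_j$ vanish at $s=0$, and $b_j=b_j^0$ there, $\tilde u(0)$ is the function \eqref{data}. Lemma~\ref{L:stab} now gives
\begin{equation}\label{close}
\|u_N(2S\tau)-\tilde u(2S)\|_{(\tau)}\lsm N^Ce^{-N}.
\end{equation}

At $s=2S$, only the principal harmonics are present. Up to constant phases, $a_1(2S)$ and $a_2(2S)$ are the amplitudes required in Definition~\ref{D:out}(2). This follows from \eqref{supp} and the bound $|a_j|_2\lsm A$. Define
$$
g_N:=a_0^0(2S)=fe^{-i\psi_0^0(2S)}.
$$
As $|b_0^0|_2\lsm1$, the estimates \eqref{lipphase} and \eqref{final} give $|a_0-a_0^0|_2\lsm\tau N^5$. Together with \eqref{close}, this shows that the remainder obeys $\|r_N\|_{(\tau)}^2\lsm\tau^2N^{10}\leq N\tau$.

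It remains to identify the limit of $g_N$. In the integral defining $\psi_0^0(2S,x)$, substitute $y=N(x-s+S)$ and use $\tau A^{2k}=N$. We obtain
$$
\psi_0^0(2S,x)=\int_{N(x-S)}^{N(x+S)}P_0\Bigl(\tfrac{|f(x)|^2}{A^2},\ \lambda^{\frac1k}\beta(y)^2,\ \lambda^{\frac1k}\beta\bigl(y-x+\tfrac yN\bigr)^2\Bigr)\,dy.
$$
The monomial of $P_0$ that does not involve $\beta$ contributes $2S\tau|f|^{2k}$. For $|x|\leq S-2$, all other monomials are supported in a fixed bounded set of $y$, which lies inside the domain of integration when $N$ is large. By \eqref{Theta} and \eqref{P0}, we conclude that $\psi_0^0(2S)\to\lambda\Theta$ in $C^\infty([-S+2,S-2])$. Hence $g_N\to e^{-i\lambda\Theta}f$ in $\Sch$.\qed

\section{Escape of the wave packets}\label{S:4}

We now show that outgoing packets have no further effect on the core. The parameters remain as in \eqref{param}. It is here that the defocusing sign becomes essential.

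\begin{prop}[Escape]\label{P:escape}
Let $u_N$ be any solutions whose initial data are outgoing with cores $g_N$. Then for every $T>0$,
$$
\lim_{N\to\infty}\ \sup_{0\leq t\leq T}\|u_N(t)-\Phi_t(g_N)\|_2=0.
$$
\end{prop}

\begin{proof}
We work on $[0,T]$ and allow constants to depend on $T$. Write $U:=\Phi_t(g_N)$, $w:=u_N-U$, and $L:=\log N$. Then
\begin{equation}\label{weq}
iw_t+w_{xx}=F(w)+e,\qtq{where}e:=F(U+w)-F(U)-F(w).
\end{equation}
Conservation of mass and energy for $u_N$ and $U$ gives
\begin{equation}\label{crude}
\|w\|_2\lsm1\qtq{and}\|w\|_{H^1}\lsm\tau^{-1}.
\end{equation}

\smallskip
\emph{Step 1: A rarefaction wave.}
Fix a real $\zeta\in C_c^\infty((-\frac12,\frac12))$ with $\int\zeta^4=\frac12$, and set
$$
Z(x):=\zeta\bigl(x-S+\tfrac32\bigr)+\zeta\bigl(N(x-S)-2\bigr),\qquad V_0(x):=\frac1\tau\int_{-\infty}^xZ(y)^4\,dy.
$$
Then $V_0$ is non-decreasing and vanishes for $x\leq S-2$. Since $S\geq4$, it equals $v_j/2\tau$ on the support of $a_{j,N}$. The formula $V(t,y+2tV_0(y))=V_0(y)$ defines a smooth solution of
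$$
V_t+2VV_x=0,\qquad t\geq0,
$$
with $0\leq V\leq1/\tau$. At the point $x=y+2tV_0(y)$, we have
$$
V_x=\frac{V_0'(y)}{1+2tV_0'(y)}\qtq{and}V_{xx}=\frac{V_0''(y)}{(1+2tV_0'(y))^3}.
$$
Since $(V_0'')^2\lsm\tau^{-1}N^2Z^2V_0'$ and $Z^2(1+2tZ^4/\tau)^{-1}\lsm(\tau/t)^{1/2}$, it follows that
\begin{equation}\label{Vbounds}
0\leq V_x\lsm\frac1{t+\tau},\qquad V_{xx}^2\lsm\frac{N^2}{\sqrt{\tau t}}\,V_x,\qquad V\leq\frac{(x-S+2)_+}{2t}.
\end{equation}

Choose smooth functions $\varphi,\tilde\varphi:[0,\infty)\to[0,1]$ as follows. The function $\varphi$ equals one on $[0,\frac1{10}]$ and vanishes on $[\frac2{10},\infty)$. The function $\tilde\varphi$ equals one on $[0,\frac2{10}]$ and vanishes on $[\frac3{10},\infty)$. Put $\chi:=\varphi(\tau V)$ and $\tilde\chi:=\tilde\varphi(\tau V)$. Both are annihilated by $\partial_t+2V\partial_x$. They vary only along characteristics that issue from $[S-2,S-1]$, where $\tau|V_0''|\lsm1$. Thus
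\begin{equation}\label{chi}
|\chi_x|+|\tilde\chi_x|\lsm\frac\tau{t+\tau}\qtq{and}|\chi_{xx}|\lsm1.
\end{equation}
Define
$$
D:=\partial_x-iV,\qquad z:=\chi w,\qquad m(t):=1+\|z(t)\|_\infty^{2k}.
$$
We use a continuity argument. Let $T_*\leq T$ be maximal such that
\begin{equation}\label{boot}
\int_0^{T_*}\|z(t)\|_\infty^{2k}\,dt\leq1.
\end{equation}
The estimates below are made on $[0,T_*]$.

\smallskip
\emph{Step 2: The source term.}
All time derivatives of $U$ at $t=0$ are supported in $[-S+3,S-3]$. By Taylor's formula,
$$
|U|+|U_x|\lsm_Mt^Mx^{-M}\qtq{for}x\geq S-2\qtq{and all}M\geq0.
$$
Combining this with the last bound in \eqref{Vbounds}, we find that $V|U|\lsm1$ everywhere, and that $|U|+|U_x|\lsm_M\tau^M$ wherever $\chi\neq1$. Next, we have the pointwise bounds
\begin{align*}
|e|&\lsm|U||w|\bigl(1+|w|^{2k-1}\bigr),\\
|De|&\lsm\bigl(|U||Dw|+|U_x||w|+V|U||w|\bigr)\bigl(1+|w|^{2k-1}\bigr).
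\end{align*}
Where $\chi=1$, we have $w=z$. Elsewhere we use \eqref{crude} and take $M$ large. This gives
\begin{equation}\label{ebounds}
\begin{gathered}
\|e\|_2\lsm m\|z\|_2+\tau^2,\qquad\|De\|_2\lsm m\bigl(\|Dw\|_2+1\bigr),\\
\int|w|^{2k+1}|e|\,dx\lsm m\int|w|^{2k+2}\,dx+1.
\end{gathered}
\end{equation}

\smallskip
\emph{Step 3: Modulated energy.}
Let
$$
\mathcal E(t):=\int|Dw|^2+\tfrac1{k+1}|w|^{2k+2}\,dx=E(w)-\int V\mu[w]\,dx+\int V^2\rho[w]\,dx.
$$
By Definition~\ref{D:out}, we have $\|r_N\|_\infty^2\lsm N$ and
$$
\mathcal E(0)\lsm N^3A^2+\tau^{-2}\cdot N\tau+A^{2k+2}/N+N^k\cdot N\tau\lsm N/\tau.
$$
Write $c_k:=\frac{2k}{k+1}$. From \eqref{local}, \eqref{weq}, and the equation for $V$, we obtain
\begin{align*}
\mathcal E'&=-\int V_x\bigl(4|Dw|^2+c_k|w|^{2k+2}\bigr)\,dx-2\Re\int V_{xx}\,\bar w\,Dw\,dx\\
&\quad+2\Im\int\overline{Dw}\,De+\overline{F(w)}\,e\,dx.
\end{align*}
By \eqref{crude}, \eqref{Vbounds}, and the Cauchy--Schwarz inequality, the second term is at most
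$$
4\int V_x|Dw|^2\,dx+CN^2(\tau t)^{-1/2}.
$$
Using also \eqref{ebounds}, we get $\mathcal E'\leq CN^2(\tau t)^{-1/2}+Cm(\mathcal E+1)$. Since $N^2\tau^{-1/2}\leq N/\tau$, Gronwall's inequality and \eqref{boot} yield
\begin{equation}\label{Ebound}
\mathcal E(t)\lsm N/\tau.
\end{equation}

\smallskip
\emph{Step 4: The mass left behind.}
Since $\mu[w]-2V\rho[w]=2\Im(\bar wDw)$, we have
$$
\frac d{dt}\|\tilde\chi w\|_2^2=4\Im\int\tilde\chi\tilde\chi_x\,\bar w\,Dw\,dx+2\Im\int\tilde\chi^2\bar we\,dx.
$$
By \eqref{chi}, \eqref{ebounds}, and \eqref{Ebound}, the right side is bounded by a constant times
$$
\|\tilde\chi w\|_2\Bigl(\frac{\sqrt{N\tau}}{t+\tau}+m\|\tilde\chi w\|_2+\tau^2\Bigr).
$$
Initially $\tilde\chi$ vanishes on both packets, so $\|\tilde\chi w(0)\|_2\leq\|r_N\|_2\lsm\sqrt{N\tau}$. Hence $\|\tilde\chi w\|_2\lsm L\sqrt{N\tau}$. Combining this with \eqref{Ebound} and $|w_x|\leq|Dw|+|w|/\tau$, we obtain
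\begin{equation}\label{zbounds}
\|z\|_2\lsm L\sqrt{N\tau},\qquad\|z_x\|_2\lsm L\sqrt{N/\tau},\qquad\|z\|_\infty^2\lsm L^2N.
\end{equation}
Moreover, $z$ solves
$$
iz_t+z_{xx}=|w|^{2k}z+G,\qtq{where}G:=\chi e+\chi_{xx}w+2\chi_xDw.
$$
The preceding estimates show that
\begin{equation}\label{Gbound}
\|G\|_{L^1_tL^2_x}\lsm L\sqrt{N\tau}.
\end{equation}

\smallskip
\emph{Step 5: Interaction Morawetz estimate.}
The $L^\infty$ bound in \eqref{zbounds} is not small. We will show that $z$ can be large only for a very short time. Now let $\rho=\rho[z]$ and $\mu=\mu[z]$. By \eqref{local}, we have $\rho_t+\mu_x=Q_1$ and $\mu_t+\Pi_x=Q_2$, where
\begin{gather*}
\Pi=4|z_x|^2-\rho_{xx}+c_k\chi^2|w|^{2k+2}+2\Re(\bar zG),\\
Q_1=2\Im(\bar zG),\qquad Q_2=4\Re(\bar Gz_x)+c_k(\chi^2)_x|w|^{2k+2}.
\end{gather*}
The quantity $\mathcal M:=\iint\operatorname{sgn}(x-y)\mu(x)\rho(y)\,dx\,dy$ therefore satisfies
$$
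\mathcal M'=2\int(\Pi\rho-\mu^2)\,dx+O\bigl(\|Q_1\|_1\|\mu\|_1+\|Q_2\|_1\|\rho\|_1\bigr).
$$
Note that $4|z_x|^2\rho-\mu^2=\rho_x^2$, and that the term in $\Pi$ involving $c_k$ is non-negative. Thus
$$
4\int\rho_x^2\,dx\leq\mathcal M'+C\|z\|_2^2\Bigl(\|z_x\|_2\|G\|_2+\frac{\tau}{t+\tau}\,\mathcal E\Bigr).
$$
We integrate in time and use $|\mathcal M|\leq2\|z\|_2^3\|z_x\|_2$, together with \eqref{Ebound}--\eqref{Gbound}. This gives
$$
\int_0^{T_*}\!\!\int\rho_x^2\,dx\,dt\lsm L^4N^2\tau.
$$
As $\|\rho\|_\infty^3\lsm\|\rho\|_1\|\rho_x\|_2^2$, we deduce that $\int_0^{T_*}\|z\|_\infty^6\,dt\lsm L^6N^3\tau^2$. By \eqref{zbounds},
$$
\int_0^{T_*}\|z\|_\infty^{2k}\,dt\lsm L^{2k}N^k\tau^2=L^{2k}N^{4-k}=o(1).
$$
This improves \eqref{boot}, so $T_*=T$ for large $N$. Finally, by \eqref{weq}, \eqref{ebounds}, and \eqref{zbounds},
$$
\|w(t)\|_2\leq\|w(0)\|_2+\|e\|_{L^1_tL^2_x}\lsm AN^{-1/2}+L\sqrt{N\tau}=o(1).\qedhere
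$$
\end{proof}

\section{Approximation of kicked solutions}\label{S:5}

A \emph{phase} is a smooth real function on $\R$ that is bounded together with each of its derivatives. We call it \emph{elementary} if it has the form $\lambda\Theta(\frac{x-a}b)$ with $\lambda,b>0$ and $a\in\R$.

\begin{prop}[One kick]\label{P:kick}
Let $f\in\Sch$ and let $\theta$ be an elementary phase. Then there are solutions $u_n$ such that $(1+|x|)u_n(0)$ is bounded in $L^2$ and
$$
u_n(t)\to\begin{cases}\Phi_t(f),&t<0,\\ \Phi_t(e^{-i\theta}f),&t>0,\end{cases}
$$
in $L^2$, locally uniformly on $\R\setminus\{0\}$.
\end{prop}

\begin{proof}
By the translation and scaling symmetries of \eqref{nls}, we may assume that $\theta=\lambda\Theta$. Suppose first that $f\in\mathcal G$, and take the solutions $u_N$ with data \eqref{data}. Then $(1+|x|)(u_N(0)-f)\to0$ in $L^2$.

The claim for $t>0$ follows from Proposition~\ref{P:pass} and from Proposition~\ref{P:escape}, applied from time $2S\tau$ onward. For $t<0$, observe that $\overline{u_N(-t,-x)}$ are also solutions. Their initial data are outgoing, with core $\overline{f(-x)}$ and zero remainder. Thus Proposition~\ref{P:escape} applies to them as well.

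The case of general $f$ follows from the density of $\mathcal G$ in $\Sch$, continuity of the flow in $H^1$, and a diagonal argument.
\end{proof}

\begin{defn}
A \emph{kicked solution} is a function $u$ that solves \eqref{nls} except at finitely many times, at each of which $u(t+)=e^{-i\theta}u(t-)$ for some phase $\theta$.
\end{defn}

Since the flow is not continuous in $L^2$, Proposition~\ref{P:kick} cannot simply be applied repeatedly. We must check that the debris from one kick remains harmless after later kicks. The pseudoconformal energy provides this.

\begin{prop}[Many kicks]\label{P:many}
Let $u$ be a kicked solution, let $\mathcal I\subset\R$ be a finite set containing none of its kick times, and let $\eps>0$. Then there is a solution $v$ to \eqref{nls} with $\|v(t)-u(t)\|_2<\eps$ for all $t\in\mathcal I$.
\end{prop}

\begin{proof}
A kick at time $t$ is an $L^2$ isometry. It increases $E^{1/2}$ by at most $\|\theta'\|_\infty\|u\|_2$, and it increases $\mathcal P^{1/2}$ by at most $2|t|\|\theta'\|_\infty\|u\|_2$.

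Suppose first that all the phases are elementary. By induction, it suffices to approximate $u$ on $\mathcal I$ by kicked solutions having the same kicks as $u$ except the first. After a time translation, the first kick occurs at time zero. Apply Proposition~\ref{P:kick} to it, with $f=u(0-)$. If there are no further kicks, we are done.

Otherwise, let $t'>0$ be the time of the second kick. Let $\tilde u_n$ be the kicked solution that equals $u_n$ before time $t'$ and then receives the remaining kicks of $u$. We have $\tilde u_n(t)\to u(t)$ in $L^2$ for all non-zero $t<t'$, and also $\tilde u_n(t'-)\to u(t'-)$. The pseudoconformal energies of the $\tilde u_n$ are bounded at time zero, and hence at all positive times. By \eqref{Linfty}, the $\tilde u_n$ are uniformly bounded on $(t',\infty)\times\R$. The estimate \eqref{Lip} then propagates the convergence to all later times.

Now let $\theta$ be an arbitrary phase. We claim that there are finite sums $\theta_n$ of elementary phases with
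\begin{equation}\label{phaseapprox}
\sup_n\|\theta_n'\|_\infty<\infty\qtq{and}e^{-i\theta_n}\to e^{-i\theta}\quad\text{locally uniformly}.
\end{equation}
After adding a multiple of $2\pi$ and cutting off at a large distance, we may assume that $0\leq\theta\in C_c^\infty$. Let $\kappa_b$ be the multiple of $\kappa(\cdot/b)$ with integral one. Then $\theta*\kappa_b\to\theta$ in $C^1$ as $b\to0$. In turn, $\theta*\kappa_b$ is a $C^1$ limit of finite Riemann sums $\sum\lambda_i\kappa(\frac{x-a_i}b)$ with $\lambda_i>0$. By \eqref{Theta}, such a sum differs from a sum of elementary phases by the constant $c_*\sum\lambda_i$. We add one more phase $\lambda\Theta(x-a)$, where $0<\lambda\leq2\pi/c_*$ is chosen to make the total constant a multiple of $2\pi$, and we send $a\to\infty$. This proves \eqref{phaseapprox}.

Replace each phase of $u$ by such a sum, leaving $u$ unchanged before the first kick. The resulting kicked solutions have bounded energy. By \eqref{Linfty}, \eqref{Lip}, and \eqref{phaseapprox}, they converge to $u$ on $\mathcal I$. Finally, split each kick into its elementary parts, applied at distinct nearby times. By continuity of the flow in $H^1$, this changes the values on $\mathcal I$ arbitrarily little. We are now in the case already treated.
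\end{proof}

\section{Proofs of Theorems~\ref{T:flex} and~\ref{T:nsqz}}\label{S:6}

It remains to show that kicked solutions can go anywhere on a sphere of $L^2$. As in \cite{BP}, we use a large phase to transport the modulus.

\begin{lem}[Steering]\label{L:steer}
Let $U$ be a solution, $T\in\R$, $\eps>0$, and $g\in L^2$ with $\|g\|_2=\|U\|_2$. For all sufficiently small $\delta>0$, there are phases $\theta_1,\theta_2$ with
$$
\bigl\|e^{-i\theta_2}\Phi_\delta\bigl(e^{-i\theta_1}U(T-\delta)\bigr)-g\bigr\|_2<\eps.
$$
\end{lem}

\begin{proof}
For an increasing diffeomorphism $Y$ of $\R$, define the unitary operator $W_Y$ by $(W_Yh)(Y(y))=h(y)/\sqrt{Y'(y)}$.

Choose smooth, strictly positive functions $h_1,g_1\in L^2$ that have equal norm, agree outside a compact set, and lie within $\eps/4$ of $|U(T)|$ and $|g|$, respectively. Define $Y$ by
$$
\int_{-\infty}^{Y(y)}g_1^2\,dx=\int_{-\infty}^yh_1^2\,dx.
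$$
Then $Y$ is the identity outside a compact set and $W_Yh_1=g_1$. Hence $|W_YU(T)|$ is within $\eps/2$ of $|g|$. Approximating the difference of the arguments by smooth functions, we find a phase $\theta$ with
\begin{equation}\label{target}
\|e^{-i\theta}W_YU(T)-g\|_2<\tfrac34\eps.
\end{equation}

For $0\leq s\leq1$, let $Y_s(y):=(1-s)y+sY(y)$ and $a(s):=W_{Y_s}U(T-\delta)$. Define $\phi$ by
$$
\phi(s,Y_s(y)):=\tfrac12\int_0^y\bigl(Y(y')-y'\bigr)\,dy'+\tfrac s4\bigl(Y(y)-y\bigr)^2.
$$
Each $\phi(s)$ is a phase, and the method of characteristics gives
$$
\phi_s+\phi_x^2=0\qtq{and}a_s+2\phi_xa_x+\phi_{xx}a=0.
$$
Consequently, $\tilde u:=ae^{i\phi/\delta}$ satisfies
$$
i\tilde u_s+\delta\tilde u_{xx}-\delta F(\tilde u)=\delta\bigl(a_{xx}-F(a)\bigr)e^{i\phi/\delta}.
$$
The right side is $O(\delta)$ in the norm $\|\cdot\|_{(\delta)}$. Lemma~\ref{L:stab}, with $\tau=\delta$ and $B=O(1)$, shows that
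$$
e^{-i\phi(1)/\delta}\,\Phi_\delta\bigl(e^{i\phi(0)/\delta}U(T-\delta)\bigr)\to W_YU(T)\quad\text{in $L^2$ as }\delta\to0.
$$
In view of \eqref{target}, we may take $\theta_1=-\phi(0)/\delta$ and $\theta_2=\theta+\phi(1)/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flex}]
Start with a solution whose value at $t_1$ has the same norm as $f_1$ and lies within $\eps/2$ of it. Suppose that we have a kicked solution of the same mass which is within $\eps/2$ of $f_i$ at time $t_i$ for all $i\leq j$. Suppose also that its kicks all occur before $t_j$ and avoid the times $t_i$.

By Lemma~\ref{L:steer}, two further kicks bring it within $\eps/4$ of $f_{j+1}$. These occur at the times $t_{j+1}-\delta>t_j$ and $t_{j+1}$. By continuity of the flow in $H^1$, we may move both kicks slightly earlier and still be within $\eps/2$ of $f_{j+1}$ at time $t_{j+1}$.

By induction, we obtain a kicked solution that is within $\eps/2$ of each $f_j$ at time $t_j$. Proposition~\ref{P:many} replaces it by a true solution, with a further error of less than $\eps/2$.
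\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:nsqz}]
By conservation of mass, $\Phi_T(B(z_*,R)\cap\Sch)$ is contained in the set \eqref{shell}. Conversely, suppose that $\bigl|\|g\|_2-\|z_*\|_2\bigr|<R$. Then the open ball $B(z_*,R)$ contains a function $f$ with $\|f\|_2=\|g\|_2$. By Theorem~\ref{T:flex}, there are solutions with $u_n(0)\to f$ and $u_n(T)\to g$ in $L^2$. Such $g$ are dense in \eqref{shell}, which proves the first assertion.

The second assertion follows, because the maximum of $|\langle l,g\rangle-\alpha|$ over the set \eqref{shell} is $R+\|z_*\|_2+|\alpha|$.
\end{proof}

\end{document}
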